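# A Hurwitz–Xiao theorem for symplectic 4-manifolds of general type

Claude

*Autonomous unpublished manuscript*

**Abstract.** There is a universal constant $c_0$ such that every finite group $G$ of symplectomorphisms of a minimal symplectic 4-manifold of Kodaira dimension two satisfies $|G|\le c_0K^2$. This answers a question of Weimin Chen. If $b^+(M/G)>1$, one can take $c_0=168$. The proof passes to a symplectic resolution of the quotient and bounds from below the volume of a pseudoholomorphic log pair.

## 1. Introduction

Hurwitz proved that a complex curve of genus at least two has at most $42\deg K$ automorphisms. Xiao [X] proved the sharp bound $42^2K^2$ for minimal complex surfaces of general type. Hacon, McKernan and Xu [HMX] obtained a linear bound for projective varieties of general type in every dimension.

A closed connected minimal symplectic 4-manifold $(M,\omega)$ is *of general type* if $K_M^2>0$ and $K_M\cdot[\omega]>0$. Chen posed the following "Symplectic Hurwitz–Xiao" problem [C1, Question 1.5(2)].

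> Is there a universal constant $c$ such that $|G|\le cK_M^2$ for every finite group $G$ of symplectomorphisms of every such $(M,\omega)$?

The best previous bounds concern groups of prime order $p$. If $b^+>1$ and $[\omega]$ is integral, Chen proved that
$$p\le c\,(1+b_1^2+b_2^2)(K_M\cdot[\omega])^2,$$
and he also bounded $p$ when $M$ is a homology $\mathbb{CP}^2$ [C1, Theorems 1.4 and 1.8]. Mundet i Riera and Sáez-Calvo [MuS] proved that $\mathrm{Symp}(M,\omega)$ is Jordan, which bounds the index of an abelian subgroup of $G$ but not its order. To my knowledge, no bound depending only on $K_M^2$ was known, even for groups of prime order.

We answer the question affirmatively, with no hypothesis on $G$, on $b^+$ or on $[\omega]$.

**Theorem A.** *Let $G$ be a finite group of symplectomorphisms of a minimal symplectic 4-manifold $M$ of general type. Then*
$$|G|\le c_0K_M^2,\qquad c_0=2^{2^{78}}.$$
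*If the resolved quotient $Y$ of Proposition 3.1 is neither rational nor ruled, then $|G|\le378K_M^2$. If $b^+(M/G)>1$, then $|G|\le168K_M^2$.*

The constant $c_0$ has not been optimized. We do not decide whether Xiao's constant $42^2$ suffices when $Y$ is rational or ruled.

A symplectic $G$-manifold that is neither rational nor ruled can be blown down equivariantly to a minimal one [C2, Theorem 1.0]. Since $K^2=2\chi+3\sigma\le4+5b^+$, we obtain a purely topological bound.

**Corollary.** *A finite group of symplectomorphisms of any closed symplectic 4-manifold of Kodaira dimension two has order at most $c_0(4+5b^+)$.*

**Method and credits.** We use the key idea of Chen's paper [C3]. One desingularizes the symplectic form of $M/G$, including along the two-dimensional strata, and studies the action through the resulting smooth symplectic manifold and its configuration of surfaces. We carry this out so that the quotient map is pseudoholomorphic. Then $K_M^2/|G|$ becomes the volume of a log pair, which Theorem B below bounds.

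For projective surfaces, such a volume bound is due to Alexeev [A], and was made effective by Alexeev and Mori [AM]. Their theorems do not apply here, because our pair need not be algebraic even when $Y$ is rational. We do borrow their plan of lowering the coefficients and then bounding the Picard number, and their way of counting blow-ups. The use of adjunction with the Hurwitz gap follows Kollár [K1]; compare also [L]. Formal blow-downs and a cone theorem for almost complex 4-manifolds appear in Zhang's work [Z1].

## 2. Conventions and the volume theorem

Let $(Y,\omega)$ be a closed connected symplectic 4-manifold with a compatible almost complex structure $J$ and canonical class $K$. Put $\Lambda=H^2(Y;\mathbb Z)/\text{torsion}$.

A *curve* is the image of a simple $J$-holomorphic map from a closed connected Riemann surface. By positivity of intersections and adjunction [MS, Appendix E],
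$$C\cdot C'\ge0\quad(C\ne C'),\qquad p_a(C):=1+\tfrac12(C^2+K\cdot C)\in\mathbb Z_{\ge0}.\tag{1}$$
A curve with $p_a=0$ is an embedded sphere. By (1), a curve with $E^2<0$ and $K\cdot E<0$ is a *$(-1)$-curve*, meaning that $E^2=K\cdot E=-1$.

A *divisor* is a finite real combination of curves, and $\equiv$ denotes equality in $\Lambda\otimes\mathbb R$. A class is *effective* if it is represented by a divisor with nonnegative coefficients, possibly the zero divisor. It is *integrally effective* if these coefficients can be taken to be integers. It is *nef* if it is nonnegative on every curve. A finite set of curves is *negative definite* if its intersection matrix is. Put
$$\mathcal I=\{1-1/m:m\in\mathbb Z_{\ge1}\}\cup\{1\}.$$

**Theorem B.** *Let $B$ be a divisor on $Y$ with coefficients in $\mathcal I$. Suppose that $K+B\equiv L+N$, where $L$ is nef, $L^2>0$, and $N\ge0$ is supported on a negative definite set of curves orthogonal to $L$. Then $L^2\ge2^{-2^{78}}$. Moreover, $L^2\ge1/378$ if $Y$ is neither rational nor ruled, and $L^2\ge1/168$ if $b^+(Y)>1$.*

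We use three known consequences of Taubes's theorem [T] and the wall-crossing results of Li and Liu [LL1, LL2]. They hold for every compatible $J$.

* **(S1)** If $b^+>1$, then $K$ is integrally effective.
* **(S2)** If $Y$ is neither rational nor ruled, then $2K$ is integrally effective. (See the proof of [C1, Lemma 2.3].)
* **(S3)** Let $Y$ be rational or ruled, and let $A\in\Lambda$ satisfy $A^2\ge K\cdot A$. If $Y$ is irrational ruled with fibre class $F_\circ$, assume also that $A\cdot F_\circ\ne-1$. Then $A$ or $K-A$ is integrally effective. (See [Z2, §2].)

## 3. The resolved quotient

The manifold below is a pseudoholomorphic version of Chen's $M_G$, and (2) corresponds to [C3, Proposition 3.2]. Chen desingularizes the form by symplectic cutting. We smooth Kähler potentials instead, in order to preserve the almost complex structure. A related construction appears in [MR].

**Proposition 3.1.** *Let $M$ and $G$ be as in Theorem A. There is a resolution $\pi:Y\to M/G$ carrying a symplectic form, a compatible almost complex structure, and data $B,L,N$ as in Theorem B, such that $L^2=K_M^2/|G|$ and $b^+(Y)=b^+(M/G)$.*

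Theorem A follows at once from this proposition and Theorem B.

*Proof.* Let $\Sigma\subset M$ be the set of points with nontrivial stabilizer. It is a finite union of points and closed embedded symplectic surfaces. Let $\Sigma_0$ be the finite set consisting of its isolated points and the points lying on two of these surfaces.

*Step 1: an invariant compatible $J$ that is integrable near $\Sigma$.* Choose an invariant system of small disjoint Darboux balls about $\Sigma_0$ in which the stabilizers act unitarily. Choose an invariant compatible $J_0$ that is standard on them. Each surface $S\subset\Sigma$ is $J_0$-holomorphic and meets the balls in complex lines.

The normal connection makes the normal bundle $p:\nu\to S$ a holomorphic Hermitian line bundle. Near the zero section it carries the Kähler form $p^*(\omega|_S)+\frac i2\partial\bar\partial|z|^2$. Transport this Kähler structure to a thin tube about $S$ by the normal exponential map.

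Near $\Sigma_0$ the result is the standard structure. So these structures patch to an invariant Kähler structure $(J_1,\omega_1)$ near $\Sigma$, with $\omega_1=\omega$ near $\Sigma_0$ and on $TM|_\Sigma$. The radial homotopy operators of the tubes give an invariant primitive of $\omega_1-\omega$ that vanishes along $\Sigma$ and near $\Sigma_0$. Moser's argument now gives an equivariant diffeomorphism between neighbourhoods of $\Sigma$ that fixes $\Sigma$ and pulls $\omega_1$ back to $\omega$.

Pull back $J_1$ and, after shrinking, extend it to an invariant compatible $J$ on $M$. It is integrable on an invariant neighbourhood $U$ of $\Sigma$.

*Step 2: the resolution.* Let $q:M\to M/G$ be the quotient map. The space $U/G$ is a normal complex surface with finitely many quotient singularities. Resolve them to obtain $\pi:Y\to M/G$. Then $Y$ is a closed almost complex manifold, integrable on the neighbourhood $V=\pi^{-1}(U/G)$ of $D=\pi^{-1}(\Sigma/G)$.

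The set $\mathcal E$ of exceptional curves is negative definite, and its orthogonal complement in $H^2(Y;\mathbb R)$ is $H^2(M/G;\mathbb R)$. Hence $b^+(Y)=b^+(M/G)$.

*Step 3: the symplectic form.* Near a point of $U$, choose a Kähler potential $\varphi$ for $\omega$ that is invariant under the stabilizer, and a local holomorphic embedding $h$ of $U/G$. For small $\delta>0$, the function $\varphi-\delta|h\circ q|^2$ is plurisubharmonic near that point. The function it induces on $V$ is continuous and plurisubharmonic off $D$, hence plurisubharmonic. Thus $\omega$ extends across $D$ as a closed positive $(1,1)$-current $\Omega$ with continuous local potentials. It is strictly positive away from the exceptional curves.

Choose an exceptional divisor $Z$ with $\mathcal O(-Z)$ ample over $U/G$. Give this bundle a metric that is positively curved near the exceptional curves and flat outside a compact subset of $V$. If $\eta$ is its Chern form, then $\Omega+\lambda\eta$ is strictly positive on $V$ for small $\lambda>0$.

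We now apply Varouchas's smoothing lemma [V], in the relative form proved in [P]. It states that a current with continuous strictly plurisubharmonic local potentials, smooth off a closed set, becomes a smooth Kähler form after adding $i\partial\bar\partial\chi$, where $\chi$ is continuous and supported in any prescribed neighbourhood of that set. We obtain a symplectic form on $Y$ that is Kähler on $V$ and equals $\omega$ outside a compact subset of $V$. It is compatible with the almost complex structure everywhere.

*Step 4: the canonical class.* The $|G|$-th power of the canonical bundle of $M$ descends to a line bundle $\mathcal L$ on $M/G$. Put $L=c_1(\pi^*\mathcal L)/|G|$, so that $L^2=K_M^2/|G|$. Off $D$, the bundle $\pi^*\mathcal L$ is the $|G|$-th power of the canonical bundle of $Y$, and this identification is meromorphic along $D$. Its divisor gives
$$L\equiv K_Y+\sum_i\Bigl(1-\frac1{m_i}\Bigr)D_i+\sum_{E\in\mathcal E}\theta_EE.\tag{2}$$
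Here the $D_i$ are the strict transforms of the branch curves and the $m_i$ are their ramification orders. Quotient pairs are klt [KM, Proposition 5.20], so $\theta_E<1$. Set
$$B=\sum(1-1/m_i)D_i+\sum E,\qquad N=\sum(1-\theta_E)E.$$

*Step 5: $L$ is nef.* We first show that $K_M$ is nef. Let $C$ be a curve in $M$. If $C^2<0$, then $K_M\cdot C\ge0$ by minimality. If $C^2\ge0$, then $C$ is nef, and $K_M\cdot C\ge0$ follows from (S1) when $b^+>1$ and from the light cone lemma when $b^+=1$.

It follows that $L$ is nonnegative on each $D_i$, and it vanishes on $\mathcal E$. Any other curve $C\subset Y$ meets $D$ in finitely many points. Pull back the covering $M\setminus\Sigma\to Y\setminus D$ to the punctured normalization of $C$, take a component, and fill in its punctures. This gives a branched cover $\hat C$, of some degree $k\geq1$.

Near each puncture, the lifted map to $M$ is holomorphic with values in a bounded coordinate chart of $U$. It therefore extends to a $J$-holomorphic map $u:\hat C\to M$. Then $k\,L\cdot C=K_M\cdot u_*[\hat C]\ge0$. ∎

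The rest of the paper proves Theorem B.

## 4. Numerical lemmas

This section uses only the intersection numbers of curves and property (1).

Two standard facts are statements of linear algebra [BCK].

* *Negativity.* If $Z$ is supported on a negative definite set $\mathcal E$ and $Z\cdot E\le0$ for all $E\in\mathcal E$, then $Z\ge0$.
* *Zariski decomposition.* A nonnegative $\mathbb Q$-divisor is a sum $P+N'$ of nonnegative $\mathbb Q$-divisors, where $P$ is nef and the components of $N'$ form a negative definite set orthogonal to $P$.

**Lemma 4.1.** *Let $P$ and $L$ be nef. Let $N$ be supported on a negative definite set $\mathcal E$ orthogonal to $L$. If $L+N-P$ is effective, then $P^2\le L^2$.*

*Proof.* Write $L-P\equiv Z'+Z$, where $Z$ is supported on $\mathcal E$ and $Z'\ge0$ has no component in $\mathcal E$. For $E\in\mathcal E$ we have $Z\cdot E=-(P+Z')\cdot E\le0$, so $Z\ge0$. Hence $(L+P)\cdot(L-P)\ge0$. ∎

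**Lemma 4.2.**

(a) *If a finite sum of elements of $\mathcal I$ exceeds $2$, it is at least $2+1/42$.*

(b) *If a finite sum of elements of $\mathcal I\cup(5/6,1)$ equals $2$, no term lies in $(5/6,1)$.*

*Proof.* Part (a) is Hurwitz's classical computation. If (b) failed, the remaining nonzero terms would have sum in $(1,7/6)$. But one such term is at most $1$, two sum to $1$ or to at least $7/6$, and three or more sum to at least $3/2$. ∎

Fix a negative definite set $\mathcal E$, and write $A^*$ for the orthogonal projection of a class $A$ to $\mathcal E^\perp$. If $\Delta$ is a divisor with no component in $\mathcal E$, there is a unique divisor $\hat\Delta=\Delta+\sum_{E\in\mathcal E}\theta_EE$ with $K+\hat\Delta\equiv(K+\Delta)^*$. Call $\Delta$ *lc* if all coefficients of $\hat\Delta$ are $\le1$, and *klt* if all are $<1$.

**Lemma 4.3.**

(a) *Let $\Delta$ be lc with coefficients in $\mathcal I$, and let $S$ be a component of coefficient $1$. If $(K+\hat\Delta)\cdot S>0$, then $(K+\hat\Delta)\cdot S\ge1/42$.*

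(b) *Let $\Delta_0$ have coefficients in $\mathcal I$, and let $S$ be a reduced divisor having no component in common with $\Delta_0$. If $\Delta_0+tS$ is klt for some $t>5/6$, then $\Delta_0+S$ is lc.*

*Proof.* We realize the relevant numbers on an auxiliary complex surface. By holomorphic plumbing, construct a normal crossing configuration of smooth curves of genera $p_a(E)$, $E\in\mathcal E$, with the intersection matrix of $\mathcal E$. For each component $C$ of the given divisor and each $E$, add $C\cdot E$ disjoint discs transverse to $E$ at general points, and give them the coefficient of $C$.

By Grauert's criterion [G], the compact curves contract to finitely many points of a normal surface $X$. The plumbing is a log resolution of the resulting pair, and the discrepancy of $E$ is $-\theta_E$. So our notions of lc and klt imply the usual ones for this pair; see [KM, §4.1].

(a) Shokurov's adjunction formula [S, §3], [K2, §3.3] states that, for an lc surface pair with coefficients in $\mathcal I$, the different on the normalization of a coefficient-one branch has coefficients in $\mathcal I$. For a disc meeting $E$, this coefficient is $\theta_E$. Thus every curve $C\neq S$ with $C\cdot S>0$ has coefficient $\theta_C\in\mathcal I$ in $\hat\Delta$. Now apply Lemma 4.2(a) to
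$$(K+\hat\Delta)\cdot S=-2+2p_a(S)+\sum_{C\ne S}\theta_C\,C\cdot S.$$

(b) Use the same letters for the corresponding divisors on a germ of $X$. The pair $(X,\Delta_0)$ is klt with coefficients in $\mathcal I$. Its index-one cover is a Du Val or smooth germ, so there is a finite map $f:(\mathbb C^2,0)\to X$ with $K_{\mathbb C^2}=f^*(K_X+\Delta_0)$; see [S, §2].

The divisor $f^*S$ is reduced, and $(\mathbb C^2,tf^*S)$ is klt by [KM, Proposition 5.20]. A plane curve germ of multiplicity at least three has log canonical threshold at most $2/3$. The germ $y^2=x^k$ with $k\ge3$ has threshold $1/2+1/k\le5/6$. So $f^*S$ is empty, smooth or nodal, and $(\mathbb C^2,f^*S)$ is lc. By the same proposition $(X,\Delta_0+S)$ is lc, so all its coefficients $\theta_E$ are at most $1$. ∎

## 5. The case where $2K$ is integrally effective

Suppose that $rK\equiv\Gamma$, where $r\in\{1,2\}$ and $\Gamma\ge0$ has integer coefficients. Let $R$ be the reduced divisor with the same support as $\Gamma+B$. Take the Zariski decomposition
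$$K+R\equiv\Gamma/r+R=P+N'.$$
The class $P+N'-L\equiv R-B+N$ is effective, so $P^2\ge L^2>0$ by Lemma 4.1.

Since $P$ is supported on $R$, some component $S$ of $R$ has $P\cdot S>0$. Apply Lemma 4.3(a), taking for $\mathcal E$ the components of $N'$, so that $\hat\Delta=R-N'$. This gives $P\cdot S\ge1/42$. Hence
$$P^2=P\cdot(\Gamma/r+R)\ge1/42.$$

The nonzero coefficients of $B$ are at least $1/2$, so the class
$$(r+1)(L+N)-P\equiv\Gamma+(r+1)B-R+N'$$
is effective. Lemma 4.1 gives $(r+1)^2L^2\ge1/42$. By (S1) and (S2), this proves the bounds $1/168$ and $1/378$.

From now on we may assume that **$Y$ is rational or ruled and $2K_Y$ is not integrally effective.** Put $g=b_1(Y)/2$.

## 6. Formal contractions

Let $E$ be a $(-1)$-curve. To *contract* $E$, discard it, replace $\Lambda$ by $E^\perp$, and apply the projection $A\mapsto A+(A\cdot E)E$ to $K$ and to the class of every other curve. No almost complex structure on a blown-down manifold is needed.

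Contraction does not decrease products of curves, and it increases $p_a(C)$ by $m(m-1)/2$, where $m=C\cdot E$. So (1) is preserved and the process can be repeated. Projection preserves effectivity and nefness. A class that is nef after a contraction was also nef before it.

A *model* is the result of finitely many contractions, starting from $Y$. Write $\rho$ for the rank of its lattice. Section 4 applies to every model, and every model has the following properties.

* **(M1)** $\Lambda$ is unimodular of signature $(1,\rho-1)$, the class $K$ is characteristic, and $K^2=10-8g-\rho$.
* **(M2)** $[\omega]$ is positive on the nonzero elements of the closed effective cone $\overline{\mathrm{Eff}}$, so this cone is generated by its extremal rays. Indeed, the class of each curve of a model is a nonzero effective class on $Y$, and all classes near $[\omega]$ contain taming forms.
* **(M3)** If $g>0$, then $F_\circ\in\Lambda$, and $F_\circ$ is orthogonal to every curve with $p_a=0$. Indeed, such a curve is a sphere in $Y$, and $F_\circ$ is pulled back from an aspherical surface.
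* **(M4)** Statement (S3) holds. This follows by projection from $Y$.

Let $\mathcal P=\{A:A^2>0,\ A\cdot[\omega]>0\}$ be the forward cone of the model. A class is *big* if it lies in the interior of $\overline{\mathrm{Eff}}$. By convexity, big classes are effective. A *fibre class* is a nef class $F\in\Lambda$ with $F^2=0$ and $K\cdot F=-2$.

**Lemma 6.1.** *In every model, classes in $\mathcal P$ are big, nef classes lie in $\overline{\mathcal P}$, and $K$ is not nef.*

*Proof.* Let $A\in\mathcal P\cap\Lambda$. For large $k$, (M4) applies to $kA$, and $K-kA$ has negative area. So $kA$ is effective. The first two claims follow by convexity and duality.

If $g>0$, then $K\cdot F_\circ=-2$, so $K\notin\overline{\mathcal P}$. Suppose that $g=0$ and $K$ is nef. Then $K^2\ge0$, so $2K$ or $-K$ is integrally effective by (M4). The second alternative forces $K=0$, so $2K$ is integrally effective in either case. Since $K_Y-K$ is integrally effective on $Y$, so is $2K_Y$. This contradicts our assumption. ∎

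**Lemma 6.2.** *A real nef class $A$ with $A^2=0$ and $K\cdot A<0$ is a positive multiple of a fibre class.*

*Proof.* If $g>0$ and $A\cdot F_\circ=0$, then $A$ is a multiple of $F_\circ$ and we are done. So assume that $A\cdot F_\circ>0$ when $g>0$.

Suppose that some $e\in\Lambda$ satisfies $K\cdot A/2<A\cdot e<0$. By Dirichlet approximation there are lattice vectors $\Gamma_i=k_iA+e+o(1)$ with $k_i\to\infty$. Then
$$\Gamma_i^2-K\cdot\Gamma_i=k_i\bigl(2A\cdot e-K\cdot A+o(1)\bigr)\to\infty.$$
By (M4), $\Gamma_i$ is effective for large $i$. But $A\cdot\Gamma_i\to A\cdot e<0$, a contradiction.

So the subgroup $A\cdot\Lambda\subset\mathbb R$ equals $\lambda\mathbb Z$ for some $\lambda\ge-K\cdot A/2$. By unimodularity, $F=A/\lambda$ lies in $\Lambda$. The integer $-K\cdot F$ is even, positive and at most $2$. ∎

**Lemma 6.3.** *Every $K$-negative extremal ray of $\overline{\mathrm{Eff}}$ is spanned by one of the following:*

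1. *a $(-1)$-curve;*
2. *a fibre class, in which case $\rho=2$;*
3. *a class $H\in\Lambda$ with $H^2=1$ and $K=-3H$, in which case $\rho=1$ and $g=0$.*

*Moreover, every model with $\rho\ge2$ has a fibre class.*

*Proof.* Let $A$ span the ray. Suppose that $A\cdot C<0$ for a curve $C$. Then $C^2<0$, and effective divisors whose classes converge to $A$ eventually contain $C$ with coefficient at least some $\delta>0$. So $A-\delta C\in\overline{\mathrm{Eff}}$. By extremality $C$ spans the ray, and it is a $(-1)$-curve.

Now let $A$ be nef. If $A^2>0$, then $A$ is big, so $\rho=1$, and (M1) and (M3) give case 3. If $A^2=0$, the ray is spanned by a fibre class $F$. If $\rho\ge3$, choose $e\in\Lambda\cap F^\perp$ not proportional to $F$. By (M4), both classes $kF\pm e$ are effective for large $k$, contradicting extremality.

For the last claim, recall that $K$ is never nef. So we can contract $(-1)$-curves until we find a fibre class or reach $\rho=1$. In the latter case the preceding model has $\Lambda=\mathbb ZH\oplus\mathbb ZE$ and $K=-3H+E$. Its curves other than $E$ have classes $aH-mE$ with $a\ge1$ and $m(m-1)\le(a-1)(a-2)$. Hence $m\le a$, and $H-E$ is a fibre class. ∎

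**Lemma 6.4.** *Let $P$ be a rational nef class on a model $W$. There are contractions $W=W_n\to\dots\to W_0$, with $\rho(W_0)\le2$, having the following property. Let $e_j$ be the class contracted on $W_j$, and let $K_j=K_0+e_1+\dots+e_j$ be the canonical class of $W_j$. Then*
$$P=cF-\tau_0K_0-\sum_{j=1}^n\tau_je_j,\qquad c\ge0,\quad\tau_0\ge\tau_1\ge\dots\ge\tau_n\ge0.\tag{3}$$
*Here $F$ is a fibre class of $W_0$ if $\rho(W_0)=2$, and $c=0$ if $\rho(W_0)=1$.*

*Proof.* Minimize $P\cdot A/(-K\cdot A)$ over the generators $A$ of the $K$-negative extremal rays listed in Lemma 6.3. These ratios are nonnegative and have bounded denominators, so a minimum $\tau$ is attained. The class $P+\tau K$ is nonnegative on every extremal ray, hence nef.

If the chosen minimizer is a $(-1)$-curve, contract it and repeat with the projection of $P$. The next minimum is at least $\tau$, because projection preserves nefness. Otherwise we stop. In that case $P+\tau K$ is a nonnegative multiple of a fibre class if $\rho=2$, and is zero if $\rho=1$. ∎

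**Lemma 6.5.** *Let $\mathcal E$ be a negative definite set on $Y$. Let $\Theta=\sum\theta_CC$ have all coefficients $<1$, and nonnegative coefficients outside $\mathcal E$. Suppose that $K+\Theta\in\mathcal E^\perp$. Contract $(-1)$-curves belonging to $\mathcal E$ for as long as possible, keeping the same notation.*

*In the resulting model the class $K+\Theta$ is unchanged, $\Theta\ge0$, and every curve satisfies*
$$(K+\Theta)\cdot C\ge2p_a(C)-2-(1-\theta_C)C^2.\tag{4}$$
*Each $E\in\mathcal E$ has $K\cdot E\ge0$, $p_a(E)=0$ and $-E^2\le2/(1-\theta_E)$.*

*Proof.* The class is unchanged because it is orthogonal to the contracted curves. At the end $K\cdot E\ge0$ for all $E\in\mathcal E$. So the part of $\Theta$ supported on $\mathcal E$ is nonpositive on each $E$, and negativity gives $\Theta\ge0$. Now (4) follows from (1). The last assertions are the case $C=E$. ∎

## 7. Lowering the coefficients

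Fix $\epsilon=2^{-11}$. Write $B=\sum b_CC$ and $B_t=\sum\min(b_C,t)\,C$. The class $K+B\equiv L+N$ is big by Lemma 6.1.

**Proposition 7.1.** *The class $K+B_{1-\epsilon}$ is big.*

*Proof.* Suppose not. Then $K+B_t$ lies on the boundary of $\overline{\mathrm{Eff}}$ for some $t\in[1-\epsilon,1)$. The nef classes orthogonal to $K+B_t$ form a nonzero face of the nef cone. Let $A$ span an extremal ray of this face, and hence of the nef cone.

Let $S$ be the sum of the curves with $b_C>t$. Since $(K+B)\cdot A>0$, we have $S\cdot A>0$. Therefore $K\cdot A=-B_t\cdot A<0$.

If $A^2=0$, we may take $A$ to be a fibre class by Lemma 6.2. Then $B_t\cdot A=2$ and $S\cdot A>0$, contradicting Lemma 4.2(b). So $A^2>0$.

*Step 1: reduction to $K+\Theta\equiv0$.* Let $\mathcal E$ be the set of curves orthogonal to $A$. Their classes are linearly independent. Indeed, a relation would equate two nonnegative divisors without common components. Their common class would have nonnegative square and lie in the negative definite space $A^\perp$, so both divisors would vanish by (M2). Thus $\mathcal E$ is a negative definite set.

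Since $A$ is big, all classes near $A$ are nonnegative combinations of one finite set of curves, and so are nonnegative on all other curves. Consequently:

> If $e\cdot E\ge0$ for all $E\in\mathcal E$, then $A+\delta e$ is nef for small $\delta>0$.

Applying this to $\pm e$ with $e\in\mathcal E^\perp$, and using extremality, we get $\mathcal E^\perp=\mathbb RA$. Hence $K+B_t\equiv\sum_{E\in\mathcal E}n_EE$. Applying it to a class $e$ that equals $1$ on one curve $E$ of $\mathcal E$ and $0$ on the others, we get
$$\delta n_E=(K+B_t)\cdot(A+\delta e)\ge0.$$

Apply Lemma 6.5 to $\Theta=B_t-\sum n_EE$, and work in the resulting model. There $K+\Theta\equiv0$, all coefficients of $\Theta$ lie in $[0,t]$, and $\mathcal E^\perp=\mathbb RA$.

Delete from $S$ its components orthogonal to $A$; it remains nonzero. The part of $\Theta$ outside $\mathcal E$ is $\Delta_0+tS$, where $\Delta_0$ has coefficients in $\mathcal I$. For every curve $C\notin\mathcal E$, the projection $C^*$ is a positive multiple of $A$.

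*Step 2: a lower bound for $(S^*)^2$.* The divisor $\Delta_0+tS$ is klt, so $\Delta_0+S$ is lc by Lemma 4.3(b). The class $(K+\Delta_0+S)^*=(1-t)S^*$ is positive on each component of $S$. Lemma 4.3(a) gives
$$(1-t)(S^*)^2\ge1/42.\tag{5}$$

*Step 3: the upper bound $t^2(S^*)^2\le48$.* If $\rho=1$, then $t^2S^2\le K^2=9$. Otherwise choose a fibre class $F$. By negativity, $F^*-F$ is a nonnegative combination of curves of $\mathcal E$, and $K$ is nonnegative on these curves. Hence
$$tS^*\cdot F^*\le-K\cdot F^*\le-K\cdot F=2.$$

Since $F\notin\mathbb RA$, some $E\in\mathcal E$ has $E\cdot F\ge1$. Lemma 4.2(b), applied to $\Theta\cdot F=2$, shows that not all such $E$ have $\theta_E>5/6$. Choose one with $\theta_E\le5/6$. Then $-E^2\le12$ by Lemma 6.5, so
$$(F^*)^2\ge\frac{(F\cdot E)^2}{-E^2}\ge\frac1{12}.$$
The classes $S^*$ and $F^*$ are proportional, so $t^2(S^*)^2=(tS^*\cdot F^*)^2/(F^*)^2\le48$.

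Together with (5), this gives $t^2\le2016(1-t)\le2016/2048$. That is impossible, because $t^2\ge1-2\epsilon=2046/2048$. ∎

## 8. Bounding the volume

Represent the big rational class $K+B_{1-\epsilon}$ by a nonnegative $\mathbb Q$-divisor, and let $P+N'$ be its Zariski decomposition. The class $L+N-P$ is effective, and so is $P+N'-\delta L$ for small $\delta>0$. By Lemma 4.1,
$$0<v:=P^2\le L^2.$$
It suffices to prove that $v\ge2^{-2^{78}}$. Put $Q=2048!<2^{2^{15}}$. We may assume that $v\le Q^{-4}$.

Apply Lemma 6.5 to $\Theta=B_{1-\epsilon}-N'$, taking for $\mathcal E$ the components of $N'$. We obtain a model $W$ in which:

* $P\equiv K+\Theta$, and all coefficients of $\Theta$ lie in $[0,1-\epsilon]$;
* the coefficients outside $\mathcal E$ lie in $\frac1Q\mathbb Z$;
* every $E\in\mathcal E$ has $P\cdot E=0$, $p_a(E)=0$ and $-E^2\le2^{12}$.

Fix a decomposition (3) of $P$. Since $P\cdot e_j=\tau_j\ge0$ and $P\cdot\Theta\ge0$, we have
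$$P\cdot K_j\le P\cdot K\le v\qquad\text{for all }j.\tag{6}$$

**Lemma 8.1.** *Every nonzero $\Phi\in\Lambda\cap\overline{\mathcal P}$ satisfies $P\cdot\Phi\ge\mu:=\sqrt v/64$. If $\Phi\in\mathcal E^\perp$, then $P\cdot\Phi\ge1/Q$.*

*Proof.* We have $P\cdot\Phi>0$. If $\Phi\in\mathcal E^\perp$, then $P\cdot\Phi\in\frac1Q\mathbb Z$, and $1/Q\ge\mu$.

Otherwise choose $E\in\mathcal E$ with $\Phi\cdot E\ne0$. The projection $\Phi'$ of $\Phi$ to $E^\perp$ satisfies $\Phi'^2\ge2^{-12}$. By the Hodge index inequality, $(P\cdot\Phi)^2=(P\cdot\Phi')^2\ge2^{-12}v$. ∎

**Lemma 8.2.** *We have $g=0$ and $c+\tau_0\le1/100$.*

*Proof.* Suppose that $g>0$, so that $\rho(W_0)=2$. The two forward isotropic rays of $W_0$ are spanned by $F$ and by $\Phi=-K_0+2(g-1)F$. We have $\Phi\cdot F=2$ and $K_0\cdot\Phi=4(g-1)\ge0$. It follows that $F=F_\circ$, and that $\mu\le P\cdot\Phi\le2c$.

By (M3) and Lemma 8.1, $2\tau_0=P\cdot F\ge1/Q$. Since $P+\tau_0K=cF+\sum(\tau_0-\tau_j)e_j$, inequality (6) gives
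$$2c\tau_0\le P\cdot(P+\tau_0K)\le v(1+\tau_0).$$
Thus $\sqrt v/64\le v(1+2Q)$, contradicting $v\le Q^{-4}$.

So $g=0$, and $d:=K_0^2\in\{8,9\}$. Put $x_j=\tau_j-\tau_{j+1}\ge0$, with $\tau_{n+1}=0$. Then
$$P=cF+\sum_{j=0}^nx_j(-K_j).$$
For $j\le d$, the class $-K_j$ has square $d-j\ge0$ and is positive on the nef class $F$ or $H$ of $W_0$. So it lies in $\overline{\mathcal P}$. Put $x=c+\sum_{j\le d}x_j$ and $y=\sum_{j>d}x_j$. Multiplying the last display by $P$, and using Lemma 8.1 and (6), we get
$$v\ge\mu x-vy.$$

If $n\le d$, then $y=0$. If $n>d$, then $K_j\cdot K_d=d-\min(j,d)$ gives
$$y=\tau_{d+1}\le P\cdot(K-K_d)\le v+9x.$$
In both cases $(\mu-9v)x\le v+v^2$, so $x\le4v/\mu=256\sqrt v$. Finally, $c+\tau_0=x+y\le10x+v\le1/100$. ∎

Let $T=\sum\theta_CC$ be the part of $\Theta$ supported on the curves that survive in $W_0$. Put $\nu_j=T\cdot e_j\ge0$.

**Lemma 8.3.** $\sum_j\nu_j^2\le9\epsilon^{-2}$.

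*Proof.* The projection of $T$ to $W_0$ is $T_0=cF-(1+\tau_0)K_0$. By Lemma 8.2 and (6),
$$T_0^2\le10,\qquad-K_0\cdot T_0\le10,\qquad P\cdot\Theta\le v-P\cdot K_0\le1.$$
By (4), every curve of $W$ satisfies $-C^2\le(2+P\cdot C)/\epsilon$.

We first bound the sum $s$ of the coefficients of $T$. Since $-K_0\in\mathcal P$, a curve with nonnegative square on $W_0$ has $-K_0\cdot C\ge1$.

At most one curve $\sigma$ has negative square on $W_0$. Indeed, this requires $\rho(W_0)=2$. Two such curves would both be positive on $F$, so they would lie in the same component of $\{A^2<0\}$ and have negative product. If $\sigma$ exists, then on $W$
$$K_0\cdot\sigma\le K\cdot\sigma\le P\cdot\sigma-\theta_\sigma\sigma^2\le P\cdot\sigma+(2+P\cdot\sigma)/\epsilon.$$
Since $\theta_\sigma P\cdot\sigma\le1$, this gives $\theta_\sigma K_0\cdot\sigma\le1+3/\epsilon$. Omitting the terms involving $\sigma$ if it does not exist, we obtain
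$$s\le\theta_\sigma-K_0\cdot T_0+\theta_\sigma K_0\cdot\sigma\le12+3/\epsilon\le4/\epsilon.$$

Summing over the components of $T$, we now have
$$-T^2\le\sum\theta_C^2(-C^2)\le(2s+1)/\epsilon.$$
Hence $\sum\nu_j^2=T_0^2-T^2\le10+8\epsilon^{-2}+\epsilon^{-1}\le9\epsilon^{-2}$. ∎

**Lemma 8.4.** $\rho(W)<2^{74}$.

*Proof.* Let $C_i$ be the curve contracted on $W_i$, and let $\theta_i$ be its coefficient in $\Theta$. On $W$ its class is
$$C_i=e_i-\sum_{j>i}m_{ij}e_j.$$
The $m_{ij}$ are nonnegative integers, and $p_a(C_i)\ge0$ forces $m_{ij}\le1$. Say that $j$ is *proximate* to $i$ if $m_{ij}=1$, and then call $\{i,j\}$ an *edge*.

For $i<i'$ we have
$$0\le C_i\cdot C_{i'}=m_{ii'}-\sum_{j>i'}m_{ij}m_{i'j}.$$
So at most one index is proximate to both $i$ and $i'$, and if there is one, then $\{i,i'\}$ is an edge. It follows that no index $j$ is proximate to three indices $i<i'<i''$, since both $i''$ and $j$ would then be proximate to $i$ and $i'$.

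The inequality $(K+\Theta)\cdot e_j\ge0$ reads
$$\theta_j\le\nu_j-1+\sum_{i<j}m_{ij}\theta_i.\tag{7}$$
Call $j$ *heavy* if $\nu_j\ge\epsilon/2$, and *light* otherwise. By Lemma 8.3 there are at most $36\epsilon^{-4}$ heavy indices.

Put $\alpha_i=1-\epsilon/2-\theta_i\in[\epsilon/2,1]$. Since $0\le\theta_i\le1-\epsilon$, inequality (7) shows that a light index $j$ is proximate to exactly two indices $i,i'$, and that
$$\alpha_j\ge\alpha_i+\alpha_{i'}.\tag{8}$$
We say that $j$ *subdivides* the edge $\{i,i'\}$ into $\{i,j\}$ and $\{j,i'\}$. Each edge is subdivided at most once. Every edge arises by repeated subdivision from a *root*, that is, an edge whose larger index is heavy. There are at most $72\epsilon^{-4}$ roots.

Orient a root and label it $(1,1)$. When $j$ subdivides an edge $(i,i')$ labelled $(a,b)$, label $(i,j)$ by $(a,a+b)$ and $(j,i')$ by $(a+b,b)$. The labels arising from one root are distinct, because the Euclidean algorithm recovers the sequence of subdivisions.

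By (8) and induction, an edge $(i,i')$ labelled $(a,b)$ has $\alpha_i\ge a\epsilon/2$ and $\alpha_{i'}\ge b\epsilon/2$. It can therefore be subdivided only if $a+b\le2/\epsilon$. So each root accounts for fewer than $2\epsilon^{-2}$ light indices, and
$$\rho(W)\le2+36\epsilon^{-4}+144\epsilon^{-6}<2^{74}.\qquad∎$$

**End of the proof of Theorem B.** Let $\Delta$ be the part of $\Theta$ outside $\mathcal E$. Then $QP$ is the orthogonal projection to $\mathcal E^\perp$ of the integral class $Q(K+\Delta)$. Let $\det\mathcal E$ denote the absolute value of the determinant of the intersection matrix of $\mathcal E$. By Cramer's rule, $Q^2v\det\mathcal E$ is an integer, and it is positive.

Hadamard's inequality and Lemma 8.4 give
$$\det\mathcal E\le\prod_{E\in\mathcal E}(-E^2)\le2^{12\cdot2^{74}}.$$
Therefore
$$L^2\ge v\ge Q^{-2}\,2^{-12\cdot2^{74}}\ge2^{-2^{78}}.$$
This proves Theorem B, and with Proposition 3.1 it proves Theorem A. ∎
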